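\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathsf U}

\title[Small hard spheres in a torus or a box]
{On the collision process of small hard spheres \\ in a torus or a box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d,N\geqslant 2$. Consider $N$ hard spheres of diameter $\eps$ in a flat $d$-dimensional torus, with absolutely continuous random initial data. We prove that their sequence of collisions converges in distribution as $\eps\to0^+$, and we identify the limit. It is a version of Kac's random collision model in which the exponential clock of each pair is replaced by a random affine lattice. For $N=2$ this is the Boltzmann--Grad limit of the periodic Lorentz gas. The limit differs from Kac's walk for every $N$, but the relative entropy between the two stays bounded as $N\to\infty$ over any fixed number of mean free times. Letting $\eps\to0^+$ and then $N\to\infty$, we derive the nonlinear spatially homogeneous Boltzmann equation from Newtonian dynamics, for all times and every initial density of finite energy. We also treat rectangular boxes and the equilateral triangle with reflecting walls.
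\end{abstract}

\maketitle

\section{Introduction}

The motion of a point particle among small periodic scatterers is by now well understood. The limiting distribution of its free path length in the plane was computed in \cite{BGZ,BZ}, and Boca and Gologan \cite{BG} treated the honeycomb and other lattices with congruence constraints. Marklof and Str\"ombergsson \cite{MS1,MS2} found the limit of the whole trajectory in every dimension (see also \cite{CG}, and \cite{LuM} for polyhedral scatterers). In these works a single particle moves, and the limiting kinetic equation is linear. Our purpose is to let the scatterers move as well. We consider a gas of $N$ small hard spheres in a periodic container. For $N=2$ the relative motion is a periodic Lorentz gas. To our knowledge the small diameter limit has not been determined for any $N\geqslant3$.

Let $L\subset\R^d$ be a lattice of covolume one and $\T=\R^d/L$. The spheres have equal masses, diameter $\eps$, centers $x_i\in\T$ and velocities $v_i\in\R^d$. For a pair $p=(i,j)$, $i<j$, put $w_p=v_i-v_j$. The spheres move freely until $x_i-x_j=\eps n$ in $\T$ for some pair $p$ and some unit vector $n$ with $w_p\cdot n<0$. The two velocities then become
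\begin{equation}\label{1.1}
v_i'=v_i-(w_p\cdot n)n,\qquad v_j'=v_j+(w_p\cdot n)n .
\end{equation}
This flow is defined almost everywhere and preserves Lebesgue measure \cite[Chapter 4]{CIP}. We draw the initial data from a fixed probability density $f$ on $\T^N\times\R^{dN}$, conditioned on the spheres being disjoint. Denote by $\eps^{1-d}t_k^\eps$, $p_k^\eps$ and $n_k^\eps$ the time, the pair and the normal of the $k$-th collision, and by $v^\eps(t)\in\R^{dN}$ the velocities at time $\eps^{1-d}t$.

To describe the limit, let $\mu_0$ and $\mu$ be the Haar probability measures on the spaces of lattices and of affine lattices of covolume one in $\R^d$. For $w\neq0$ let $P_w$ be the orthogonal projection on $\R w$ and let
\[
\DD(w)=\{b\in w^\perp:|b|<1\}.
\]
The $(d-1)$-dimensional volume of this disc is denoted by $\kappa$. In the \emph{lattice Kac process} every pair $p$ carries an affine lattice $\Lambda_p$, and the rules are as follows.
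\begin{enumerate}
\item[(a)] At time $0$ the $\Lambda_p$ have law $\mu$ and are independent of each other and of the velocities.
\item[(b)] The lattice $\Lambda_p$ is translated with velocity $w_p$. When one of its points arrives at a point $b\in\DD(w_p)$, the pair $p$ collides according to \eqref{1.1}, with
\begin{equation}\label{1.2}
n=b-\sqrt{1-|b|^2}\;w_p/|w_p| .
\end{equation}
\item[(c)] After this collision $\Lambda_p$ is replaced by $b'+\Lambda^0$, where $b'=n-P_{w_p'}n$ and $\Lambda^0$ has law $\mu_0$. The lattices of the $2(N-2)$ pairs that share one sphere with $p$ are replaced by samples of $\mu$. All these samples are independent of each other and of the past. The other lattices are kept.
\end{enumerate}
The point $b'$ is leaving $\DD(w_p')$ and does not count as an arrival. We write $(t_k,p_k,n_k)$ for the collisions of this process and $v(t)$ for its velocities.

\begin{theorem}\label{T1}
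Let $d,N\geqslant2$, let $f$ be any probability density, and let $v(0)$ be distributed according to the velocity marginal of $f$.

{\em (i)} For every $k$, as $\eps\to0^+$,
\[
\Big(v^\eps(0),(t_l^\eps,p_l^\eps,n_l^\eps)_{l\leqslant k}\Big)\ \Longrightarrow\ \Big(v(0),(t_l,p_l,n_l)_{l\leqslant k}\Big).
\]
Moreover $v^\eps\Rightarrow v$ in the Skorokhod space $D([0,\infty),\R^{dN})$.

{\em (ii)} Let $F(\sigma)$ be the $\mu$-probability that an affine lattice misses a given circular cylinder of radius $1$ and length $\sigma$. Then
\[
\lim_{\eps\to0^+}\P(t_1^\eps>t)=\E\prod_{i<j}F\big(t\,|v_i(0)-v_j(0)|\big),\qquad t>0 .
\]
\end{theorem}

The function $F$ is the limiting repartition function of the free path length in the periodic Lorentz gas with a random starting point. It is explicit for $d=2$ \cite{BZ}, and $F(\sigma)\asymp1/\sigma$ as $\sigma\to\infty$ in every dimension \cite{MS3}.

Theorem \ref{T1} should be set against the model that Kac \cite{Kac} proposed as a substitute for this mechanical system. In \emph{Kac's walk} each pair collides at rate $|w_p|\,db$, $b\in\DD(w_p)$, regardless of the past. Given the initial velocities, the first collision time then has an exponential tail, whereas in Theorem \ref{T1} its tail has order $t^{-N(N-1)/2}$. Thus Kac's master equation fails for every fixed $N$. We show that it becomes accurate for large $N$.

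The spatially homogeneous Boltzmann equation for hard spheres reads, for bounded Lipschitz $\varphi$,
\begin{equation}\label{1.3}
\langle F_t,\varphi\rangle=\langle F_0,\varphi\rangle+\int_0^t\mathcal Q(F_s,\varphi)\,ds ,
\end{equation}
where
\[
\mathcal Q(m,\varphi)=\frac12\iint|v-v_*|\int_{\DD(v-v_*)}\big(\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)\big)\,db\,m(dv)\,m(dv_*)
\]
and $v',v_*'$ are given by \eqref{1.1} and \eqref{1.2}. For every probability measure $F_0$ with finite second moment, \eqref{1.3} has exactly one global solution that conserves mass, momentum and energy \cite[Theorem 1.5]{LM} (see also \cite{MW}). Let $\operatorname{dist}$ be the bounded Lipschitz distance between measures.

\begin{theorem}\label{T2}
{\em (i)} Start the lattice Kac process and Kac's walk from the same pairwise distinct velocities, with $\sum_i|v_i|^2\leqslant NE$. Let $T>0$ and $\lambda=\kappa T\sqrt E$. If $N\geqslant8\lambda^2$, then on the time interval $[0,T/N]$ the relative entropy of the first velocity process with respect to the second is at most $\lambda+8\lambda^3$.

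{\em (ii)} Let $f_0$ be a probability density on $\T\times\R^d$ with $\iint|v|^2f_0<\infty$, and take $f=f_0^{\otimes N}$. Let $m_t^{N,\eps}$ be the empirical distribution of the velocities of the hard spheres at time $t/(N\eps^{d-1})$. Let $F_t$ be the conservative solution of \eqref{1.3} with $F_0=\int f_0\,dx$. Then for all $T,\eta>0$,
\[
\lim_{N\to\infty}\ \limsup_{\eps\to0^+}\ \P\Big(\sup_{t\leqslant T}\operatorname{dist}\big(m_t^{N,\eps},F_t\big)>\eta\Big)=0 .
\]
\end{theorem}

The interval in (i) contains of the order of $N$ collisions, yet the bound does not depend on $N$. By the entropy inequality, any sequence of events whose probabilities tend to zero for Kac's walk has the same property for the lattice Kac process.

The Boltzmann equation was derived from Kac's walk by Sznitman \cite{Sz}, and with rates by Mischler and Mouhot \cite{MM}. These results start from random collisions. The derivations from Newtonian dynamics, by Lanford \cite{La} for short times and by Deng, Hani and Ma \cite{DHM1,DHM2} for as long as a regular solution exists, concern the regime where $N\eps^{d-1}$ is of order one, or grows slowly. There they yield the spatially inhomogeneous equation. Theorem \ref{T2} concerns the opposite regime, where the mean free path is much longer than the container and the arithmetic of the torus is felt. Our proof gives no rate in $\eps$, and the range between the two regimes is not covered.

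As with the billiards in \cite{BG}, unfolding allows us to pass to some containers with walls. Let $\Delta$ be the fundamental polytope of a cocompact discrete reflection group $G\ltimes L$, where $G\subset O(d)$ is finite. Examples are rectangular boxes and the equilateral triangle. The regular hexagon is not of this form, and we do not treat it.

\begin{theorem}\label{T3}
Suppose that the centers of the spheres move in $\Delta$ and are reflected specularly at $\partial\Delta$. Then Theorem \ref{T1} {\em (i)} holds for the unfolded motion, with one lattice for every triple $(i,j,g)$, $i<j$, $g\in G$, and with the renewal rule stated in Section 6. Theorem \ref{T2} {\em (ii)} holds for the empirical distribution at time $\operatorname{vol}(\Delta)\,t/(N\eps^{d-1})$, after this distribution and $F_0$ are averaged over $G$.
\end{theorem}

The main difficulty is rule (c). A collision renews $2N-3$ lattices, which must become independent of each other and of the entire past, although the collision supplies only $d-1$ parameters. We do not try to equidistribute these lattices for each given past. Instead we prove two weaker facts. Liouville's theorem shows that their limiting law is absolutely continuous with respect to a product of Haar measures. A displacement along an expanding wave front shows that this law is invariant, with the past held fixed, under a unipotent flow. The flow is ergodic, and independence follows.

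The description of a free flight by a lattice comes from \cite{MS1,MS2}, and independent lattices appear for unions of fixed scatterer configurations in \cite{MS4}. The wave front formulas are those of Sinai and Chernov \cite{SC}, and we average over small pieces of a front as in the method of standard pairs \cite{CD}.

\section{The lattices attached to pairs of spheres}

We rescale space and time by $\eps^{d-1}$. The positions $y_i=\eps^{d-1}x_i$ lie in $\R^d/L_\eps$, where $L_\eps=\eps^{d-1}L$. Their velocities are still $v_i$, and the diameter of the spheres becomes
\[
\rho=\eps^d .
\]
For $w\neq0$ and $p=(i,j)$ set
\[
D(w)=P_w+\rho^{-1}(I-P_w),\qquad \Lambda_p^\eps=D(w_p)(y_i-y_j+L_\eps),\qquad \Lambda_p^{\eps,0}=D(w_p)L_\eps .
\]
Both lattices have covolume one. While neither $i$ nor $j$ collides, $\Lambda_p^\eps$ is translated with velocity $w_p$. The two spheres touch exactly when a point $z\in\Lambda^\eps_p$ reaches the boundary of the ellipsoid
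\begin{equation}\label{2.1}
\big\{z:\ \rho^{-2}|P_{w_p}z|^2+|z-P_{w_p}z|^2\leqslant1\big\},
\end{equation}
which shrinks to the closure of $\DD(w_p)$ as $\eps\to0^+$. The normal is then given by \eqref{1.2} with $b=z-P_{w_p}z$. Just after the collision,
\begin{equation}\label{2.2}
\Lambda_p^\eps=b'+\rho P_{w'_p}n+\Lambda_p^{\eps,0}.
\end{equation}

We use three known results.
\begin{enumerate}
\item[(F1)] Every nontrivial one-parameter unipotent subgroup of $SL_d(\R)$ acts as a mixing flow for both $\mu_0$ and $\mu$. This is the Howe--Moore theorem \cite{HM}, since $SL_d(\R)$ is ergodic for both measures.
\item[(F2)] Let $u$ be a random unit vector with an absolutely continuous law, and let $x\in\R^d\setminus\mathbb QL$. As $\eps\to0^+$, the lattices $D(u)L_\eps$ and $D(u)(\eps^{d-1}x+L_\eps)$ converge in distribution to $\mu_0$ and $\mu$ respectively. Each of them is asymptotically independent of $u$ \cite[Section 5]{MS1}.
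\item[(F3)] The mean number of points of a $\mu$-random affine lattice in a Borel set equals the volume of the set. The same holds for the nonzero points of a $\mu_0$-random lattice \cite{Si}. Also, directly from the definition of $\mu$,
\[
\int\sum_{z\in\Lambda}\phi(z,\Lambda-z)\,d\mu(\Lambda)=\iint\phi(z,\Lambda^0)\,dz\,d\mu_0(\Lambda^0)\qquad(\phi\geqslant0).
\]
\end{enumerate}

\begin{lemma}\label{L1}
As $\eps\to0^+$, locally uniformly in $w\neq0$ and $\zeta\in\R^d$,
\[
D(w+\rho\zeta)D(w)^{-1}\longrightarrow U(w,\zeta):=I-|w|^{-2}(\zeta-P_w\zeta)\,w^{T}.
\]
\end{lemma}

\begin{proof}
Put $\zeta^\perp=\zeta-P_w\zeta$. We have
\[
D(w+\rho\zeta)-D(w)=(1-\rho^{-1})(P_{w+\rho\zeta}-P_w)\longrightarrow-|w|^{-2}\big(\zeta^\perp w^T+w(\zeta^\perp)^T\big).
\]
Multiply on the right by $D(w)^{-1}$, which tends to $P_w$.
\end{proof}

If $\zeta\notin\R w$, then $h\mapsto U(w,h\zeta)$ is a nontrivial one-parameter unipotent group. For $\xi\in\R^{dN}$ and $p=(i,j)$ write $\xi_p=\xi_i-\xi_j$. Given a family of lattices $\Gamma=(\Gamma_p)$ indexed by some of the pairs, set
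\[
\UU(v,\xi)\Gamma=\big(U(w_p,\xi_p)\Gamma_p\big)_p .
\]
By (F1), the flow $h\mapsto\UU(v,h\xi)$ is mixing for a product of Haar measures whenever $\xi_p\notin\R w_p$ for all the pairs involved.

The next lemma is a form of the disjointness of ergodic systems from the identity \cite{Fu}.

\begin{lemma}\label{L2}
Let $m$ be a probability measure on a Polish space. Let $(U_h^v)_{h\in\R}$ be $m$-preserving flows that depend measurably on $v\in\R^{dN}$ and are ergodic for almost every $v$. Let $(\Theta,\Gamma)$ be random and let $v$ be a function of $\Theta$. Assume that the law of $(v,\Gamma)$ is absolutely continuous with respect to $dv\otimes m$, and that $(\Theta,U_h^v\Gamma)$ has the same law as $(\Theta,\Gamma)$ for every $h$. Then $\Gamma$ has law $m$ and is independent of $\Theta$.
\end{lemma}

\begin{proof}
For bounded measurable $\phi$ and $\chi$,
\[
\E\,\chi(\Theta)\phi(\Gamma)=\E\Big(\chi(\Theta)\,\frac1H\int_0^H\phi(U_h^v\Gamma)\,dh\Big).
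\]
As $H\to\infty$ the inner average tends to $\int\phi\,dm$ outside a $dv\otimes m$-null set, by Birkhoff's theorem. Hence it does so almost surely.
\end{proof}

\begin{proposition}\label{P1}
Suppose that $v\in\R^{dN}$ has a fixed density and is independent of the positions, whose law may depend on $\eps$. For each $p=(i,j)$ in some set of pairs, make one of the following choices:
\begin{itemize}
\item $\Gamma_p^\eps=\Lambda_p^{\eps,0}$ and $m_p=\mu_0$;
\item $\Gamma_p^\eps=\Lambda_p^\eps$ and $m_p=\mu$, provided that $x_i-x_j$ has a fixed density on $\T$.
\end{itemize}
Then $(v,\Gamma^\eps)$ converges in distribution to $\operatorname{law}(v)\otimes\bigotimes_pm_p$.
\end{proposition}

\begin{proof}
Weight the law of $v$ by a bounded nonnegative function. The direction of $w_p$ remains absolutely continuous, so (F2) gives
\begin{equation}\label{2.3}
(v,\Gamma_p^\eps)\Longrightarrow\operatorname{law}(v)\otimes m_p\qquad\text{for each }p .
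\end{equation}
In particular the family is tight. Let $(v,\Gamma)$ be a limit along a subsequence.

Fix $\xi\in\R^{dN}$. Replacing $v$ by $v+\rho\xi$ changes the joint law of positions and velocities by $o(1)$ in total variation. By Lemma \ref{L1}, $(v,\UU(v,\xi)\Gamma)$ therefore has the same law as $(v,\Gamma)$.

We argue by induction on the number of pairs. Single out a pair $p$, and choose $\xi$ with $\xi_p=0$ and $\xi_q\neq0$ for all $q\neq p$. The flow $\UU(v,h\xi)$ fixes $\Gamma_p$. For almost every $v$ it is mixing on the product of the other factors. By induction, $(v,(\Gamma_q)_{q\neq p})$ has the product law. Lemma \ref{L2}, applied with $\Theta=(v,\Gamma_p)$, now completes the proof.
\end{proof}

We also need some elementary properties of the limiting process. Consider a newly sampled lattice $\Lambda$ in rule (a) or (c), moving in the direction $u=w/|w|$. Its \emph{clock} $(\sigma,b)$ consists of the distance it travels until the first arrival at $\DD(w)$, and the point of arrival.

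\begin{lemma}\label{L3}
Almost surely the clock is finite, a single point arrives at that moment, and no point of $\Lambda$ other than $b'$ lies on the boundary of the half-cylinder $\{b-su:b\in\DD(w),\ s>0\}$. The clock has a density $\Psi\leqslant1$ with respect to $d\sigma\,db$, and $\P(\sigma>s)\geqslant1-\kappa s$. If $\Lambda$ has law $\mu$, then also $\Psi(\sigma,b)\geqslant1-\kappa\sigma$.
\end{lemma}

\begin{proof}
The assertion about the boundary and the bounds on $\Psi$ from above and on $\P(\sigma>s)$ from below are first moment estimates from (F3). Apply (F3) also to the linear part of $\Lambda$ and to its dual. Almost surely neither contains a nonzero vector orthogonal to $u$. So two points never arrive together, and the linear flow in direction $u$ on the quotient torus is minimal, which makes $\sigma$ finite.

If $\Lambda$ has law $\mu$, then by the last formula in (F3), $\Psi(\sigma,b)$ is the probability that $b-\sigma u+\Lambda^0$ has no further point in a cylinder of volume $\kappa\sigma$. This probability is at least $1-\kappa\sigma$.
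\end{proof}

The history of the velocities reveals only one thing about a clock in use, namely that it has not yet rung. Given this history, the pair $p$ therefore collides with intensity
\begin{equation}\label{2.4}
|w_p|\,h_p(b)\,db\,dt,\qquad h_p(b)=\frac{\Psi(\sigma_p,b)}{\P(\sigma>\sigma_p)},
\end{equation}
where $\sigma_p$ is the distance travelled by $\Lambda_p$ since its last renewal. Almost surely no two pairs collide simultaneously. The maps $b\mapsto v_i'$ and $b\mapsto v_j'$ are injective, so velocities that are pairwise distinct at time $0$ almost surely remain so.

Finally, $t_k\to\infty$ almost surely. Indeed, relative speeds are bounded in terms of the initial energy. So there is $\delta>0$ such that each new clock rings within time $\delta$ with conditional probability at most $1/(4N)$. The first $k$ collisions create fewer than $2Nk$ clocks, of which at most $(\frac12+o(1))k$ are this short. If the $t_k$ were bounded, all but finitely many collisions would be caused by distinct short clocks, a contradiction.

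\section{The contribution of one collision}

Throughout this section we assume that
\begin{equation}\label{3.1}
f(x,v)=f_1(x)f_2(v),
\end{equation}
with $f_1$ continuous and $f_2$ bounded and supported in $\{|v|\leqslant R_0\}$.

Let $S_l$ be the family of all lattices $\Lambda_p$ just after the $l$-th collision, and put $c_l=(t_l,p_l,n_l)$ and $t_0=0$. Define the histories
\[
H_k=(v(0),S_0;\,c_1,S_1;\,\dots;\,c_k,S_k),\qquad\Theta_k=(H_{k-1},c_k).
\]
Define $H_k^\eps$ and $\Theta_k^\eps$ in the same way for the hard spheres. All velocities up to and including those produced by the $k$-th collision are continuous functions of $\Theta_k$.

We call $\Theta_k$ \emph{regular} if the following conditions hold.
\begin{itemize}
\item All these relative velocities are nonzero, and $0<t_1<\dots<t_k$.
\item For each $l\leqslant k$, at most two lattice points meet the closed discs during $[t_{l-1},t_l]$. They are the point departing at time $t_{l-1}$ (if $l\geqslant2$) and the point arriving at time $t_l$. Both lie in the open discs.
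\end{itemize}
By Section 2, the history of the lattice Kac process is almost surely regular. A regular history has a relatively compact neighborhood $\OO$ on which the following quantities are bounded away from zero: the gaps $t_l-t_{l-1}$, the relative speeds, the numbers $|w_{p_l}\cdot n_l|$, and the distances from all other lattice points to the discs during $[t_{l-1},t_l]$.

\begin{lemma}\label{L4}
If $H_{k-1}^\eps\Rightarrow H_{k-1}$, then $\Theta_k^\eps\Rightarrow\Theta_k$.
\end{lemma}

\begin{proof}
By Skorokhod's theorem we may assume almost sure convergence, with $\Theta_k$ regular. For small $\eps$ the only lattice points that can meet the ellipsoids \eqref{2.1} before time $t_k+o(1)$ are those close to the departing point and to the arriving point. The former is the contact point in \eqref{2.2}. It is leaving a convex set along a straight line and does not return. The latter enters its ellipsoid at a time and place that converge to the time and place of the arrival at the disc.
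\end{proof}

For the rest of the section we assume that $\Theta_k^\eps\Rightarrow\Theta_k$. We fix $p=(i,j)$ and condition on $p_k^\eps=p$. The letter $v$ now denotes the velocities just after the $k$-th collision. Let $\Gamma^\eps$ consist of $\Lambda_p^{\eps,0}$ and of the lattices $\Lambda_q^\eps$ with $q$ sharing one sphere with $p$, all taken just after this collision. Put
\[
m=\mu_0\otimes\mu^{\otimes2(N-2)}.
\]

\begin{lemma}\label{L5}
The family $\Gamma^\eps$ is tight. In any subsequential limit $(\Theta_k,\Gamma)$ of $(\Theta_k^\eps,\Gamma^\eps)$, the law of $(v,\Gamma)$ is absolutely continuous with respect to $dv\otimes m$.
\end{lemma}

\begin{proof}
We work in the original units. At every time, the law of the gas is at most a constant times Lebesgue measure on $\{|v|\leqslant R_0\}$. The flux of Lebesgue measure out of the contact set of $p$ is $\eps^{d-1}(w_p\cdot n)_+\,dn\,dx'\,dv$ per unit time, where $x'=(x_a)_{a\neq i}$ and $x_i=x_j+\eps n$. Bound the contribution of the $k$-th collision by that of all collisions of $p$ before time $\eps^{1-d}T$. For bounded continuous $\phi\geqslant0$ this gives
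\[
\E\big(\phi(v,\Gamma^\eps);\ t_k^\eps\leqslant T\big)\leqslant CT\int_{S^{d-1}}\int_{\T^{N-1}}\int_{|v|\leqslant R_0}\phi(v,\Gamma^\eps)\,dv\,dx'\,dn ,
\]
with $C$ independent of $\eps$ and $\phi$.

For fixed $n$, the relative position of every pair other than $p$ is uniform under $dx'$. By Proposition \ref{P1}, the right-hand side tends to $C'T\int_{|v|\leqslant R_0}\int\phi\,dm\,dv$. Since $t_k^\eps$ is tight, both assertions follow.
\end{proof}

Fix a unit vector $e\in\R^d$. Define $\xi(v)\in\R^{dN}$ by
\begin{equation}\label{3.2}
\xi_i=e-P_{w_p}e,\qquad\xi_j=-\xi_i,\qquad\xi_a=0\quad(a\neq i,j).
\end{equation}
This is an infinitesimal change in the outcome of the collision. For almost every $v$ we have $\xi_q\notin\R w_q$ for all pairs $q$ that meet $p$. Hence the flow
\[
U_h^v=\UU\big(v,h\xi(v)\big)
\]
is mixing for $m$, for almost every $v$. The next lemma realizes this flow by changing the initial positions, with almost no effect on the earlier history.

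Let $\Theta^*$ be regular, with a neighborhood $\OO$ as above. Shrinking $\OO$, we may fix a time $s$ that lies between $t_{k-1}$ and $t_k$ and is bounded away from both, for all histories in $\OO$. Let $\OO'$ be a neighborhood of $\Theta^*$ whose closure lies in $\OO$.

Fix the initial velocities. Let $\mathcal A$ be the set of initial positions $y(0)$ whose orbit begins with $k$ binary nongrazing collisions, has no other contact up to then, and satisfies $\Theta_k^\eps\in\OO$. This set is open. The estimates below are uniform in the initial velocities and positions.

\begin{lemma}\label{L6}
The map $y(0)\mapsto y(s)$ is a local diffeomorphism on $\mathcal A$. Let $\eps$ be small, let $y(0)\in\mathcal A$ satisfy $\Theta_k^\eps\in\OO'$, and let $Q$ be a parallelepiped of diameter $O(\rho^{3/2})$ containing $y(s)$. Then the map has a smooth inverse branch $\psi:Q\to\mathcal A$ through $y(0)$, with the following properties.

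{\em (i)} $\|D\psi\|\leqslant1$, and $\Theta_k^\eps$ varies by $o(1)$ on $\psi(Q)$.

{\em (ii)} $|\det D\psi|$ is constant on $Q$ up to a factor $1+o(1)$.

{\em (iii)} For each fixed $h$ there is a vector $a=O(1)$, depending on the branch, such that moving $y(s)$ by $\rho^2a$ within $Q$ changes $v$ by $\rho h\xi(v)+o(\rho)$ and changes the positions at the $k$-th collision by $O(\rho^2)$.
\end{lemma}

\begin{proof}
We follow an infinitesimal variation $(\delta y,\delta v)$ of the orbit, taken at fixed times, with $\delta v(0)=0$.

Consider a collision of a pair $(i',j')$ with normal $n$, incoming velocities $v^-$ and relative velocity $w$. Let $\nu\in\R^{dN}$ have components $n/\sqrt2$ and $-n/\sqrt2$ in positions $i'$ and $j'$, and zero elsewhere. We use three linear maps:
\begin{itemize}
\item $R$ is the reflection in $\nu^\perp$;
\item $J$ is the projection onto $\nu^\perp$ along $v^-$;
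\item $\Pi$ is the orthogonal projection onto the vectors with components $\zeta,-\zeta$ in positions $i',j'$ and zero elsewhere, where $\zeta\perp n$.
\end{itemize}
The collision time varies by $-\langle\delta y^-,\nu\rangle/\langle v^-,\nu\rangle$ and the collision point by $J\delta y^-$. Hence $\delta\nu=\sqrt2\,\rho^{-1}\Pi J\delta y^-$. Differentiating $v^+=Rv^-$ gives
\begin{equation}\label{3.3}
\delta y^+=R\,\delta y^-,\qquad\delta v^+=R\big(\delta v^-+\rho^{-1}M\delta y^-\big),\qquad M=2|w\cdot n|\,J^T\Pi J .
\end{equation}
The matrix $M$ is positive semidefinite of rank $d-1$. Both $R$ and $M$ are smooth functions of $(v^-,n)$ and do not involve $\eps$.

It follows that $\delta v=B\,\delta y$ at all times, with $B$ symmetric and positive semidefinite. Initially $B=0$. At a collision,
\begin{equation}\label{3.4}
B^+=R\big(B^-+\rho^{-1}M\big)R .
\end{equation}
A free flight of duration $\tau$ multiplies $\delta y$ by $A=I+\tau B^+\geqslant I$, and it ends with
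\begin{equation}\label{3.5}
B=\tau^{-1}(I-A^{-1})\leqslant\tau^{-1}I .
\end{equation}
Thus $|\delta y|$ is nondecreasing in time. The map $y(0)\mapsto y(s)$ is a local diffeomorphism whose local inverses have derivative of norm at most $1$. Its Jacobian is the product of the numbers $\det A$ over the flights in $[0,s]$.

\smallskip
\emph{Variation of the history.} Consider a path in $\mathcal A$ along which $y(s)$ travels a distance $O(\rho^{3/2})$. All the flights have durations bounded below. By \eqref{3.5}, the velocities before the $k$-th collision vary by $O(\rho^{3/2})$. So do the times $t_1,\dots,t_k$ and the positions at these times. For $l<k$ the normal $n_l$ is the direction of a velocity jump whose size is bounded below, so it also varies by $O(\rho^{3/2})$. The last normal $n_k$ varies by $O(\rho^{1/2})$. By Lemma \ref{L1}, each lattice in $S_0,\dots,S_{k-1}$ is moved by an affine map that is $o(1)$-close to the identity. Hence $\Theta_k^\eps$ varies by $o(1)$.

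\smallskip
\emph{Existence of the branch.} Lift to $\mathcal A$ a segment of $Q$ that starts at $y(s)$. As long as the lift exists, it is Lipschitz and its history stays in a fixed compact subset of $\OO$. So it has a limit at the end of its interval of existence. The corresponding orbits converge to a broken line with the same $k$ nongrazing collisions. By the choice of $\OO$, this broken line has no other contact. The limit therefore belongs to $\mathcal A$, and the lift extends over the whole segment. Lifting all these segments gives $\psi$ and proves (i).

\smallskip
\emph{Proof of (ii).} We show by induction on $l<k$ that the matrix $B$ at the end of each flight is bounded and varies by $o(1)$ on the branch. At the $l$-th collision, $R$ and $M$ vary by $O(\rho^{3/2})$. By \eqref{3.4}, $B^+$ varies by $o(1)$ in norm. Let $A=I+\tau B^+$ and $\tilde A=I+\tilde\tau\tilde B^+$ belong to two points of the branch. Since $\|A^{-1}\|\leqslant1$ and $\|A^{-1}B^+\|\leqslant1/\tau$,
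\[
A^{-1}\tilde A-I=\tilde\tau A^{-1}(\tilde B^+-B^+)+(\tilde\tau-\tau)A^{-1}B^+=o(1).
\]
Hence $\det\tilde A/\det A=1+o(1)$ and $\tilde A^{-1}-A^{-1}=o(1)$. Formula \eqref{3.5} completes the induction, and (ii) follows.

\smallskip
\emph{Proof of (iii).} Let $B=B(s)$ and $\tau=t_k-s$, and let $R,M$ belong to the $k$-th collision. By \eqref{3.3} the outgoing velocities satisfy
\[
\delta v=\big(RB+\rho^{-1}RM(I+\tau B)\big)\,\delta y(s).
\]
The quantities $R,M,B,\tau$ are bounded and vary by $o(1)$ on the branch.

By conservation of momentum and energy, the range of $RM$ lies in the space of vectors with components $\zeta,-\zeta$ in positions $i,j$ and zero elsewhere, where $\zeta$ is orthogonal to the outgoing $w_p$. Both spaces have dimension $d-1$, so they coincide, and they contain $\xi(v)$. Since the rank is constant and the parameters stay in a compact set, at one point of the branch we can solve
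\[
RM(I+\tau B)a=h\xi(v)
\]
with $a=O(1)$. Integrating along a segment with increment $\rho^2a$ gives the assertion about $v$. The positions at the collision move by $O(\rho^2)$, because $J(I+\tau B)$ is bounded.
\end{proof}

\begin{proposition}\label{P2}
We have $(\Theta_k^\eps,\Gamma^\eps)\Rightarrow(\Theta_k,\Gamma)$, where $\Gamma$ has law $m$ and is independent of $\Theta_k$.
\end{proposition}

\begin{proof}
Let $(\Theta_k,\Gamma)$ be a subsequential limit. By Lemmas \ref{L2} and \ref{L5}, it suffices to prove that its law is invariant under $(\Theta,\Gamma)\mapsto(\Theta,U_h^v\Gamma)$. This map fixes $\Theta$, and countably many neighborhoods $\OO'$ cover the regular histories. It is therefore enough to show that
\begin{equation}\label{3.6}
\E\,\Phi(\Theta_k^\eps,U_h^v\Gamma^\eps)-\E\,\Phi(\Theta_k^\eps,\Gamma^\eps)\longrightarrow0
\end{equation}
for continuous, compactly supported $\Phi$ that vanish for $\Theta\notin\OO'$.

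Fix the initial velocities. Subdivide a fundamental domain of $(\R^d/L_\eps)^N$ into congruent parallelepipeds $Q$ that are similar to it and have diameter $\asymp\rho^{3/2}$. By Lemma \ref{L6}, the initial positions that contribute to \eqref{3.6} are covered by images $\psi(Q)$ of inverse branches. Two branches of a local diffeomorphism over the same connected set either coincide or have disjoint images. So these images are disjoint up to null sets.

On one branch, regard $\Theta_k^\eps$, $v$ and $\Gamma^\eps$ as functions of $y=y(s)\in Q$. Suppose that $y$ and $y+\rho^2a$ both lie in $Q$. A displacement $O(\rho^2)$ of the positions translates each lattice by $O(\rho)$. Hence Lemma \ref{L1} and Lemma \ref{L6} (i), (iii) give
\[
\Phi\big(\Theta_k^\eps(y+\rho^2a),\Gamma^\eps(y+\rho^2a)\big)=\Phi\big(\Theta_k^\eps(y),U_h^{v(y)}\Gamma^\eps(y)\big)+o(1).
\]
The symmetric difference of $Q$ and $Q+\rho^2a$ has volume $O(\rho^{1/2})\operatorname{vol}Q$. The function $f_1$ varies by $o(1)$ on $\psi(Q)$, and $|\det D\psi|$ is constant up to a factor $1+o(1)$. After the change of variables $y(0)=\psi(y)$, the contributions of $\psi(Q)$ to the two expectations in \eqref{3.6} therefore differ by $o(1)$ times the normalized volume of $\psi(Q)$. Summing over the branches and integrating over the initial velocities proves \eqref{3.6}.
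\end{proof}

\section{End of the proof of Theorem \ref{T1}}

Convex combinations of densities of the form \eqref{3.1} are $L^1$-dense among probability densities. Conditioning on disjointness changes the initial law by $o(1)$ in total variation. Both laws in Theorem \ref{T1} (i) depend linearly on the initial law and contract total variation, so we may assume \eqref{3.1}.

We prove by induction that $H_k^\eps\Rightarrow H_k$. The case $k=0$ is Proposition \ref{P1}. If $H_{k-1}^\eps\Rightarrow H_{k-1}$, then Lemma \ref{L4} and Proposition \ref{P2} give the joint limit of $\Theta_k^\eps$ and $\Gamma^\eps$ on each event $\{p_k^\eps=p\}$. The family $S_k^\eps$ is now determined as follows.
\begin{itemize}
\item For $q$ disjoint from $p$, the lattice $\Lambda_q^\eps$ is the one in $S_{k-1}^\eps$, translated by $(t_k^\eps-t_{k-1}^\eps)w_q$.
\item The lattice $\Lambda_p^\eps$ is given by \eqref{2.2}.
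\item The remaining lattices are components of $\Gamma^\eps$.
\end{itemize}
In the limit this is exactly rule (c). Hence $H_k^\eps\Rightarrow H_k$, which contains the first assertion of (i).

The limiting jump times are positive, distinct, and tend to infinity. So the convergence of the jump times and of the successive velocities implies convergence in the Skorokhod topology.

Part (ii) follows from (i) and rule (a), because $\Lambda_p$ has no arrival before time $t$ exactly when it misses a cylinder of radius $1$ and length $t|w_p|$. \qed

\section{The passage to Kac's walk and to the Boltzmann equation}

Consider the lattice Kac process on $[0,T/N]$, with $\sum_i|v_i|^2\leqslant NE$ and $N\geqslant8\lambda^2$. Energy is conserved, so at all times
\begin{equation}\label{5.1}
|w_p|\leqslant\sqrt{2NE},\qquad\sum_i|v_i|\leqslant N\sqrt E,\qquad\sum_p|w_p|\leqslant N^2\sqrt E .
\end{equation}
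In particular no lattice travels far:
\[
\kappa\sigma_p\leqslant\delta:=\lambda\sqrt{2/N}\leqslant\tfrac12 .
\]
Call a pair \emph{recent} if the last collision of each of its two spheres was with the other. Recent pairs are disjoint, and all other pairs carry lattices sampled from $\mu$. Lemma \ref{L3} and \eqref{2.4} give
\begin{equation}\label{5.2}
|h_p-1|\leqslant2\delta\quad\text{if $p$ is not recent},\qquad0\leqslant h_p\leqslant2\quad\text{if $p$ is recent}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2} {\em (i)}]
Kac's walk has the intensity \eqref{2.4} with $h_p=1$. The relative entropy equals
\[
\E\int_0^{T/N}\sum_p|w_p|\int_{\DD(w_p)}(h_p\log h_p-h_p+1)\,db\,dt .
\]
Use $h\log h-h+1\leqslant(h-1)^2$ together with \eqref{5.1} and \eqref{5.2}. The result is at most
\[
\frac{\kappa T}{N}\Big(4\delta^2N^2\sqrt E+N\sqrt E\Big)=8\lambda^3+\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} {\em (ii)}]
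By Theorem \ref{T1} it suffices to prove the convergence, as $N\to\infty$, of the empirical distribution $m_t^N$ of the lattice Kac process at time $t/N$. From here on we follow the martingale method of \cite{Sz}.

Let $E_0=\langle F_0,|v|^2\rangle$. By the law of large numbers, $m_0^N\to F_0$ and the mean energy tends to $E_0$. So we may assume that the mean energy is at most $E=E_0+1$. Let $\varphi$ be bounded and Lipschitz. A collision changes $\langle m_t^N,\varphi\rangle$ by $O(1/N)$. By \eqref{2.4}, \eqref{5.1} and \eqref{5.2}, uniformly for $t\leqslant T$,
\begin{equation}\label{5.3}
\langle m_t^N,\varphi\rangle=\langle m_0^N,\varphi\rangle+\int_0^t\mathcal Q(m_s^N,\varphi)\,ds+\mathcal M_t+O(N^{-1/2}),
\end{equation}
where $\mathcal M$ is a martingale with $\E\mathcal M_T^2=O(1/N)$.

The quantity $\mathcal Q(m_s^N,\varphi)$ is bounded, and so are the second moments of $m_s^N$. Hence the processes $m^N$ are tight, and their limit points are continuous in time. The integrand defining $\mathcal Q$ is continuous in $(v,v_*)$ and grows at most linearly. So $\mathcal Q(\cdot,\varphi)$ is weakly continuous on sets of probability measures with bounded second moment. By \eqref{5.3}, every limit point $m_t$ almost surely solves \eqref{1.3}, with $m_0=F_0$ and $\langle m_t,|v|^2\rangle\leqslant E_0$.

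Such a solution conserves momentum, by truncation of $\varphi(v)=v$ and dominated convergence. That it cannot lose energy is known \cite{Lu,MW}, and we recall an argument. For $\varphi_r(v)=\min(|v|^2,r)$,
\[
\varphi_r(v')+\varphi_r(v_*')-\varphi_r(v)-\varphi_r(v_*)\geqslant-\min(|v|^2,|v_*|^2)\geqslant-|v||v_*| ,
\]
and the left-hand side tends to $0$ as $r\to\infty$. The function $|v||v_*||v-v_*|$ is integrable for $m_s\otimes m_s$, uniformly in $s$. Fatou's lemma in \eqref{1.3} gives $\langle m_t,|v|^2\rangle\geqslant E_0$.

Thus $m_t$ is conservative, and $m_t=F_t$ by uniqueness. The limit is continuous and deterministic, so the convergence is uniform on $[0,T]$, in probability.
\end{proof}

\section{The conversion from a container with walls to a torus}

We now prove Theorem \ref{T3}. Normalize $L$ to have covolume one, so that $\operatorname{vol}(\Delta)=1/|G|$. Let $\pi:\R^d\to\Delta$ be the folding map. Unfold the trajectory of each sphere separately, so that it moves freely on $\T$ between collisions with other spheres. For a reflection group,
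\[
|\pi(x)-\pi(x')|=\min_{g\in G,\ \ell\in L}|x-gx'-\ell| .
\]
Hence the spheres $i$ and $j$ collide when $x_i-gx_j=\eps n$ in $\T$ for some $g\in G$.

We call $p=(i,j,g)$ a \emph{channel}, and put
\[
w_p=v_i-gv_j,\qquad\xi_p=\xi_i-g\xi_j,\qquad\Lambda_p^\eps=D(w_p)(y_i-gy_j+L_\eps).
\]
For almost every orbit, all collisions between spheres occur while both centers lie in the interior of $\Delta$, where $\pi$ is a local isometry. The collision law in the channel $p$ is then \eqref{1.1}, applied to $v_i$ and $gv_j$.

In the limiting process every channel carries a lattice, and rules (a) and (b) are unchanged. \emph{After a collision in $p=(i,j,g)$, the lattice $\Lambda_p$ is replaced by $b'+\Lambda^0$ as in rule (c). The lattice of every other channel involving $i$ or $j$ is replaced by an independent sample of $\mu$, except that of $(i,j,-g)$ when $-I\in G$, which is kept.} The exception arises because the collision conserves $v_i+gv_j$.

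The contact set of a channel is the image of the contact set of a pair under an isometry of the configuration space. So \eqref{3.3} and Lemmas \ref{L4} and \ref{L6} carry over, once \eqref{3.2} is modified by setting $\xi_j=-g^{-1}\xi_i$. The family $\Gamma^\eps$ is now indexed by the renewed channels. The only new feature is that two channels may join the same two spheres. This matters in four places. Let $p=(i,j,g)$ and $q=(i,j,g')$, with $g'\neq g$.

\smallskip
\emph{Proposition \ref{P1}.} We need a vector $\xi$ with $\xi_p=0$ and with nonzero component in every other channel. On the subspace $\{\xi_p=0\}$ we have $\xi_q=(g-g')\xi_j$, which does not vanish identically. A generic vector of this subspace will do.

\smallskip
\emph{Lemma \ref{L5}.} The position hypothesis in Proposition \ref{P1} was used only to obtain \eqref{2.3}. On the contact set of $p$ we have
\[
x_i-g'x_j=\eps n+(g-g')x_j ,
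\]
and $(g-g')x_j\notin\mathbb QL$ for almost every $x_j$. So (F2) applies to the second term. The first term translates $\Lambda_q^\eps$ by $n-P_{w_q}n+o(1)$, and $\mu$ is translation invariant. Hence \eqref{2.3} still holds for $q$.

\smallskip
\emph{Ergodicity of $U_h^v$.} Suppose that $g'\neq-g$. Then
\[
\xi_q=(I+g'g^{-1})(e-P_{w_p}e),\qquad w_q=w_p+(g-g')v_j .
\]
The vectors $e-P_we$ span $\R^d$ and depend analytically on $w$, so $\xi_q\neq0$ for almost every $w_p$. Fix such a $w_p$. If $w_q\in\R\xi_q$ for a set of $v_j$ of positive measure, then the range of $g-g'$ is a line containing $w_p$. This happens only for a null set of $w_p$. Therefore $\xi_q\notin\R w_q$ for almost every $v$, and the flow is mixing.

\smallskip
\emph{Regularity of the limiting process.} For $g'\neq-g$, the outgoing $w_q$ is a nonconstant affine function of the outgoing $w_p$, which has an absolutely continuous law on a sphere. So $w_q\neq0$ almost surely. The proof that $t_k\to\infty$ is unchanged, with $N|G|$ in place of $N$.

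\smallskip
Sections 3 and 4 now give the first assertion of Theorem \ref{T3}.

For the second assertion, note that a channel can fail to carry a lattice sampled from $\mu$ only if its two spheres form a recent pair. So \eqref{5.2} holds for channels, on the time interval $[0,T/(N|G|)]$. Let $\bar m_t^N$ be the average over $G$ of the empirical distribution at time $t/(N|G|)$. It is the same for the folded and the unfolded velocities. The collision law commutes with orthogonal maps, so summing \eqref{2.4} over the channels gives \eqref{5.3} with $\bar m^N$ in place of $m^N$. The rest of Section 5 applies as written. \qed

\begin{thebibliography}{99}

\bibitem{BG} F.\,P. Boca, R.\,N. Gologan, \emph{On the distribution of the free path length of the linear flow in a honeycomb}, Ann. Inst. Fourier 59 (2009), 1043--1075.

\bibitem{BGZ} F.\,P. Boca, R.\,N. Gologan, A. Zaharescu, \emph{The statistics of the trajectory of a certain billiard in a flat two-torus}, Comm. Math. Phys. 240 (2003), 53--73.

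\bibitem{BZ} F.\,P. Boca, A. Zaharescu, \emph{The distribution of the free path lengths in the periodic two-dimensional Lorentz gas in the small-scatterer limit}, Comm. Math. Phys. 269 (2007), 425--471.

\bibitem{CG} E. Caglioti, F. Golse, \emph{On the Boltzmann--Grad limit for the two dimensional periodic Lorentz gas}, J. Stat. Phys. 141 (2010), 264--317.

\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CD} N. Chernov, D. Dolgopyat, \emph{Brownian Brownian motion I}, Mem. Amer. Math. Soc. 198 (2009).

\bibitem{DHM1} Y. Deng, Z. Hani, X. Ma, \emph{Long time derivation of the Boltzmann equation from hard sphere dynamics}, arXiv:2408.07818.

\bibitem{DHM2} Y. Deng, Z. Hani, X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

\bibitem{Fu} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.

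\bibitem{HM} R. Howe, C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem{Kac} M. Kac, \emph{Foundations of kinetic theory}, Proc. Third Berkeley Symposium, vol. III, 1956, 171--197.

\bibitem{La} O.\,E. Lanford, \emph{Time evolution of large classical systems}, Lecture Notes in Physics 38, Springer, 1975, 1--111.

\bibitem{Lu} X. Lu, \emph{Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation}, J. Stat. Phys. 96 (1999), 765--796.

\bibitem{LM} X. Lu, C. Mouhot, \emph{On measure solutions of the Boltzmann equation, part I: moment production and stability estimates}, J. Differential Equations 252 (2012), 3305--3363.

\bibitem{LuM} C. Lutsko, J. Marklof, \emph{Loss of memory in the periodic Ehrenfest model with small polyhedral scatterers}, arXiv:2609.04371.

\bibitem{MS1} J. Marklof, A. Str\"ombergsson, \emph{The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems}, Ann. of Math. 172 (2010), 1949--2033.

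\bibitem{MS2} J. Marklof, A. Str\"ombergsson, \emph{The Boltzmann--Grad limit of the periodic Lorentz gas}, Ann. of Math. 174 (2011), 225--298.

\bibitem{MS3} J. Marklof, A. Str\"ombergsson, \emph{The periodic Lorentz gas in the Boltzmann--Grad limit: asymptotic estimates}, Geom. Funct. Anal. 21 (2011), 560--647.

\bibitem{MS4} J. Marklof, A. Str\"ombergsson, \emph{Power-law distributions for the free path length in Lorentz gases}, J. Stat. Phys. 155 (2014), 1072--1086.

\bibitem{MM} S. Mischler, C. Mouhot, \emph{Kac's program in kinetic theory}, Invent. Math. 193 (2013), 1--147.

\bibitem{MW} S. Mischler, B. Wennberg, \emph{On the spatially homogeneous Boltzmann equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 467--501.

\bibitem{Si} C.\,L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.

\bibitem{SC} Ya.\,G. Sinai, N.\,I. Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42 (1987), 181--207.

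\bibitem{Sz} A.-S. Sznitman, \emph{\'Equations de type de Boltzmann, spatialement homog\`enes}, Z. Wahrsch. Verw. Gebiete 66 (1984), 559--592.

\end{thebibliography}

\end{document}
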